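\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Zb}{\overline{\Z}}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\one}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\id}{\operatorname{id}}
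\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\Wg}{\operatorname{Wg}}

\begin{document}

\title{On the integrality of fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex fusion category is the generic fiber of a finite tensor category over the ring of integers of a number field, compatibly with a given braiding, spherical or ribbon structure. The reduction is semisimple at every prime which does not divide the global dimension.
\end{abstract}

\maketitle
\addtocounter{section}{-1}

\section{Introduction}

A modular category gives rise to a Reshetikhin--Turaev TQFT, and a spherical fusion category to a Turaev--Viro TQFT \cite{RT,TV,Tu}. In both cases the main input is a finite list of complex numbers, the $6j$-symbols, which are defined up to a change of bases. By Ocneanu rigidity \cite{ENO} they can be chosen algebraic. Rigidity says nothing about their denominators.

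Denominators were first studied for the invariants of closed 3-manifolds that come from quantum groups. These invariants were shown to be algebraic integers at roots of unity of prime order in \cite{Mu,MR,MW,Le}, and for integral homology spheres in \cite{Ha,HL}. Beliakova, Chen and Le \cite{BCL} removed both restrictions for $SU(2)$ and $SO(3)$. One motivation for this work was the search for TQFTs over rings of integers. For $SO(3)$ at prime order, Gilmer and Masbaum \cite{Gi,GM} found natural lattices in the vector spaces attached to surfaces.

The strongest form of the integrality problem asks for an integral structure on the category itself. In this paper we solve it for all fusion categories.

The example to keep in mind is the category of representations of a finite group $G$. It comes from the category of $\Z G$-modules, which can be reduced modulo any prime. The reductions are not always semisimple, and this cannot be avoided in general: the Ising category has a $6j$-symbol $\pm1/\sqrt2$ which no change of bases removes. So by an {\em integral model} of a fusion category we mean the category of modules over an order, with a tensor product for which all lattices are rigid. The precise definition is in Section \ref{models}.

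Masbaum and Wenzl \cite{MW} constructed semisimple integral forms of quantum group categories at roots of unity of prime order. Etingof and Gelaki \cite{EG} studied the reduction of general fusion categories, and found the primes of semisimple reduction for group-theoretical categories and for simply laced quantum groups. Non-semisimple reductions of the $sl_2$ categories are the higher Verlinde categories of \cite{BEO,Co,STWZ}. All these constructions start from a group or a quantum group. For an abstract fusion category, as far as we know, a reduction was available only outside an unspecified finite set of primes. The corresponding statement for Hopf algebras is false, since some semisimple Hopf algebras have no Hopf order \cite{CM}.

\begin{Thm}\label{main1}
Every complex fusion category $\cC$ has an integral model over the ring of integers of a number field. If $\cC$ is braided, spherical or ribbon, the model can be chosen compatible with this structure. Its reduction at every prime is a finite tensor category with the same Frobenius--Perron dimension as $\cC$.
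\end{Thm}

Thus every fusion category, including the exotic ones that come from subfactors, has a modular representation theory in the sense of Brauer at each prime (Lemma \ref{brauer}). One cannot hope for split models over cyclotomic fields, even for modular categories \cite{MS,GSY}.

The second theorem locates the denominators of the $6j$-symbols. Let $\Zb$ be the ring of all algebraic integers and $\dim\cC\in\Zb$ the global dimension.

\begin{Thm}\label{main2}
At a prime $\fp$ of $\Zb$ not dividing $\dim\cC$, the reduction of any integral model is a fusion category with the same fusion rules as $\cC$. In suitable bases, the associativity matrices of $\cC$ and their inverses have entries in $\Zb[1/\dim\cC]$.

Consequently, lifting is a bijection from the equivalence classes of fusion categories of non-zero global dimension over $\Zb/\fp$ onto the equivalence classes of complex fusion categories of global dimension prime to $\fp$.
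\end{Thm}

The lifting map was constructed in \cite{ENO}, and Etingof \cite{E2} proved that it is injective. What is new here is that it is onto.

As a byproduct, the link between the category and 3-manifolds takes the following form. We normalize the Reshetikhin--Turaev invariant by $\tau(S^3)=1$.

\begin{Cor}\label{main3}
Let $\cM$ be a ribbon integral model of a modular category. Let $\Gamma$ be a ribbon graph in a closed connected oriented 3-manifold $M$, with edges colored by lattices of $\cM$ and coupons by morphisms of $\cM$. Then $\tau(M,\Gamma)$ is an algebraic integer.
\end{Cor}

For links and the modular categories of $SU(2)$ and $SO(3)$, this recovers the result of \cite{BCL}.

The proof of Theorem \ref{main1} runs from topology to algebra: we construct the integral category out of the integrality of link invariants. The latter is proved in the Appendix with harmonic maps to buildings. The principle that integrality follows from the vanishing of symmetric differentials is well known \cite{GS,Ka,BKT,BDDM}, and Godfard \cite{Go} applied the archimedean theory to modular functors. Our contribution at this point is a cabling argument which makes the differentials vanish.

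Two further ideas are needed. To pass from links to graphs, we average over all choices of bases and let a valuation select a good one. Invariant theory is used for a related purpose in \cite{E2}. To pass from graphs to an abelian category, we measure lattices by a real-valued volume. It gives exactness and the existence of projective objects, which in \cite{BEO,Co} come from the structure of tilting modules.

Our method does not decide whether a semisimple reduction exists as soon as $\fp$ divides none of the squared norms of the simple objects. For group-theoretical categories this is proved in \cite{EG} using the Ito--Michler theorem.

Apart from standard facts on tensor categories \cite{EGNO} and TQFTs \cite{Tu,BK}, the main results used without proof are Theorem \ref{harmonic} on harmonic maps and the characterization of exact algebras in \cite{CST}.

Section \ref{notations} contains the definitions and the plan of the proof. In Section \ref{forms} we construct norms on the spaces of morphisms. Section \ref{volume} introduces the volume, and Section \ref{projectives} the projective objects. The last two sections treat ribbon categories and general fusion categories, respectively.

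\section{Integral models and link invariants}\label{notations}

\subsection{Notations}
We regard complex fusion categories, with their additional structures, as defined over $\Qb$. The simple objects are denoted by $V_i$. We write $d(X)$ for the Frobenius--Perron dimension, and $\dim X$ for the categorical dimension when it is defined. Put $H(X)=\Hom(\one,X)$. Let $e_X\in\End(X)$ be the projector onto the sum of all copies of $\one$ in $X$.

Fix a prime $p$ and a $p$-adic absolute value on $\Qb$, with valuation ring $\cO_0$. A valued extension $K$ of $\Qb$ is called {\em large} if it is algebraically closed and spherically complete, with $|K^*|=\R_{>0}$. Every real-valued extension of $\Qb$ is contained in a large one. We write $\cO$, $\fm$, $k$ for the valuation ring, its maximal ideal and its residue field, and $v=-\log|\cdot|$. The rings $\cO$ and $\cO_0$ are henselian, with algebraically closed residue fields.

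All norms are ultrametric. Over a large field, a finite dimensional normed space has an orthonormal basis adapted to any given flag. Hence unit balls of norms are the same as lattices. The {\em length} of $\bigoplus_j\cO/a_j\cO$ is $\sum_j v(a_j)$. It is additive in exact sequences, and is denoted by $\len$.

\subsection{Integral models}\label{models}
Let $S$ be a commutative ring and $A$ an $S$-algebra which is finitely generated and projective over $S$. Let $\cM$ be the category of finitely presented $A$-modules. A module is a {\em lattice} if it is projective over $S$. Suppose $\cM$ has an $S$-linear monoidal structure $\ot$ which is right exact in each variable. Then
\begin{equation}\label{eqT}
X\ot Y=T\ot_{A\ot_SA}(X\ot_SY),\qquad\text{where } T=A\ot A .
\end{equation}
We impose three conditions.
\begin{enumerate}
\item[(M1)] The unit object is a lattice.
\item[(M2)] Projective modules have left and right duals, which are projective.
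\item[(M3)] The functors $A\ot-$ and $-\ot A$ are given by projective $A\ot_SA^{\rm op}$-modules.
\end{enumerate}
All this is described by finitely many matrices over $S$ satisfying polynomial equations. In particular, there is a base change $\cM_{S'}$ for every $S\to S'$.

We call $\cM$ a {\em model of $\cC$ over $S$} if $S$ is a subring of an algebraically closed field $K\supset\Qb$ and $\cM_K$ is monoidally equivalent to $\cC_K$. It is {\em compatible} with a braiding or a spherical structure if the corresponding natural isomorphisms come from isomorphisms of $\cM$ on projective objects.

\begin{lemma}\label{rigid}
Suppose $S$ is a field or a Dedekind domain and {\rm (M1)--(M3)} hold. Then the rigid objects of $\cM$ are exactly the lattices.
\end{lemma}

\begin{proof}
If $X$ is rigid, then $X\ot_SN=X\ot(\one\ot_SN)$ is exact in the $S$-module $N$, so $X$ is a lattice.

Conversely, let $X$ be a lattice and let $[X,-]$ be the right adjoint of $-\ot X$. To find a left dual we must show that the canonical map $\theta_X\colon X\ot[X,\one]\to[X,X]$ is invertible. Choose a projective $Q$ with $Q^*=A$. Then $[Q\ot X,-]=[X,-]\ot A$, and $\theta_X\ot A$ is the canonical map $X\ot[Q\ot X,\one]\to[Q\ot X,X]$. By (M3), $Q\ot X$ is projective, hence rigid, so this map is invertible. The functor $-\ot A$ is exact. It is faithful because $\one$ is a quotient of a free module. Hence $\theta_X$ is invertible. Right duals are treated in the same way.
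\end{proof}

The lemma also holds over $\cO_0$, which is a union of discrete valuation rings.

\begin{lemma}\label{brauer}
Let $\cM$ be a model of $\cC$ over $\cO$ or $\cO_0$, with residue field $k$.

(a) $\cM_k$ is a finite tensor category.

(b) Suppose the base is $\cO_0$. For a simple $N\in\cM_k$, let $P_N\in\cM$ be the projective which lifts its projective cover. In the real Grothendieck group of $\cC$ we have
\begin{equation}\label{regular}
\sum_N d(N)\,[P_N]=\sum_i d(V_i)\,[V_i].
\end{equation}
In particular, $\cM_k$ and $\cC$ have the same Frobenius--Perron dimension.
\end{lemma}

\begin{proof}
(a) By Lemma \ref{rigid}, $\cM_k$ is a finite multitensor category. If its unit had distinct simple summands $\one_1,\one_2$, then $A_k\ot\one_1$ and $\one_2\ot A_k$ would be non-zero projectives with zero product. Their lifts would give two non-zero objects of $\cC_K$ with zero product, which is impossible.

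(b) For a lattice $L$, the multiplicity $[L_k:N]$ is the rank of $\Hom(P_N,L)$. Hence reduction defines a homomorphism of Grothendieck rings, and the multiplicity of $N$ in the reduction of $V_i$ equals that of $V_i$ in $P_N$. This homomorphism preserves $d$, because $d$ is the only positive character. This gives \eqref{regular}. Now apply $d$ to both sides.
\end{proof}

\begin{lemma}\label{criterion}
Suppose that $S=\cO$, that {\rm (M1)} and {\rm (M2)} hold, and that $A_k\ot N$ and $N\ot A_k$ are projective in $\cM_k$ for every $N\in\cM_k$. Then {\rm (M3)} holds.
\end{lemma}

\begin{proof}
Let $B$ be one of the two bimodules. By (M2) it is projective as a left module, so it is free over $\cO$. Also $B_k\ot_{A_k}-$ is exact. Therefore
$$\Ext^1_{A_k\ot_k A_k^{\rm op}}\big(B_k,\Hom_k(N,N')\big)=\Ext^1_{A_k}(B_k\ot_{A_k}N,N')=0 .$$
Every simple bimodule has the form $\Hom_k(N,N')$, so $B_k$ is projective. Its projective lift maps isomorphically onto $B$, by Nakayama's lemma and a comparison of ranks.
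\end{proof}

\subsection{Colored links}
The following is the only analytic ingredient of the paper. It is proved in Appendix A.

\begin{thm}\label{links}
In a ribbon fusion category, the invariant of every colored framed link in $S^3$ is an algebraic integer.
\end{thm}

\subsection{Strategy for the proof of Theorems \ref{main1} and \ref{main2}}
We work at one prime and allow very large fields of coefficients. We begin with a ribbon category $\cB$.

Theorem \ref{links} allows us to choose bases in all the spaces $H(X)$ so that every closed ribbon graph is integral, up to one fixed denominator for each coupon. It is essential that this denominator does not depend on $X$. Errors of bounded size can then be removed by passing to tensor powers. In this way we obtain multiplicative norms and a self-dual volume.

We enlarge the category until it has kernels and certain limits. The volume bounds the size of an essential cover of $\one$. This yields a projective generator, whose endomorphism ring is the required order.

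A general fusion category is the category of modules over a commutative algebra in a ribbon category, and we take the order of power-bounded elements in this algebra. Since a model is a finite amount of data, it descends to $\Qb$. Finally we glue the models found at different primes.

\section{Forms with bounded denominators}\label{forms}

From now until Section \ref{general}, $\cB$ is a ribbon fusion category.

\subsection{Existence}
Let $K$ be large and $0\ne\kappa\in\cO_0$. A {\em $\kappa$-form} of $\cB$ over $K$ is a small ribbon category $\cT$ equivalent to $\cB_K$, together with $\cO$-submodules $\cT(X,Y)\subset\Hom(X,Y)$ of {\em integral} morphisms, with the following properties.
\begin{enumerate}
\item[(F1)] Integral morphisms are closed under composition and tensor product. They include the identities, the structure maps of direct sums and duals, and the monoidal and ribbon structure isomorphisms with their inverses.
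\item[(F2)] $\cT(\one,\one)=\cO$.
\item[(F3)] For every $X$ we have $\kappa e_X=\sum_j g_jf_j$ with $g_j\in\cT(\one,X)$ and $f_j\in\cT(X,\one)$.
\end{enumerate}
The words monomorphism, epimorphism and isomorphism refer to the semisimple category $\cT$. An {\em isometry} is an integral isomorphism with integral inverse. Isomorphic objects which are not isometric should be thought of as different lattices in one representation.

By (F3), a linear form on $H(X)$ which is integral on $\cT(\one,X)$ lies in $\kappa^{-1}\cT(X,\one)$.

\begin{prop}\label{exist}
The category $\cB$ has a $\kappa$-form for some $\kappa$ and $K$.
\end{prop}

\begin{proof}
Since $\cB$ is a full ribbon subcategory of its Drinfeld center, we may assume that it is modular. Put $c=p\dim\cB$.

Let $X$ run over the tensor words in the $V_i$ and their duals, and let $N_X=\dim H(X)$. The bases of $H(X)$ form a copy of $GL_{N_X}$. Let $K'$ be the fraction field of $\bigotimes_X\Qb[GL_{N_X}]$. Over $K'$ we have a tautological basis $g^X_j$ of $H(X)$, and the dual basis $f^X_j$ of $\Hom(X,\one)$. Consider ribbon graphs whose coupons are colored by the morphisms $cg_j^X$ and $cf_j^X$. The values of the closed graphs span an $\cO_0$-subalgebra $B\subset K'$.

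We claim that $1/p\notin B$. Let us average the value of a closed graph over all bases, with respect to the Haar functional. The result is zero unless, for each $X$, the graph has the same number $n=n_X$ of coupons of type $g^X$ and of type $f^X$. In that case we use the Weingarten formula \cite{CS}. Averaging over $GL_N$, with $N=N_X$, gives a sum over the matchings between the two kinds of coupons, in which each matched pair is replaced by $c^2\sum_j g_j\ot f_j$. The coefficients are sums of the numbers
$$\Wg(\sigma)=\frac1{n!}\sum_{\lambda}\frac{\chi^\lambda(1)\chi^\lambda(\sigma)}{\prod_{(a,b)\in\lambda}(N+b-a)},\qquad\sigma\in S_n,$$
where $\lambda$ runs over the partitions of $n$ with at most $N$ rows. The product in the denominator divides $(n+N^2)!$, and $|m!|\ge|p|^m$. Hence $|\Wg(\sigma)|\le|p|^{-2n-N^2}$.

Move each coupon next to its partner by an isotopy. The pair becomes $c^2e_X$. By modularity, $(\dim\cB)\,e_X$ is obtained by encircling $X$ with a loop colored by $\sum_i\dim(V_i)V_i$, see \cite[\S3.1]{BK}. Only links remain. By Theorem \ref{links} and the choice of $c$, the average has absolute value at most $\prod_X|p|^{-N_X^2}$, where the product is over the words which occur in the coupons. This bound does not depend on the number of coupons. An expression for $1/p$ in $B$ would use finitely many words, and its powers would use the same words. So all the numbers $|p|^{-m}$ would be bounded. This proves the claim.

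Choose a valuation ring $\cO'\supset B$ of $K'$ in which $p$ is not a unit. Then $S=\cO'[1/p]$ is a valuation ring containing $\Qb$. In its residue field $K''$, the image $\cO''$ of $\cO'$ is a valuation ring with $\cO''[1/p]=K''$. Therefore
$$|x|=\inf\{|p|^{m/n}: x^n\in p^m\cO''\}$$
is an absolute value on $K''$ which extends that of $\Qb$ and is at most 1 on $\cO''$. Let $K\supset K''$ be large.

The $S$-spans of the graphs with boundary form a ribbon category over $S$. Its module of morphisms $\one\to X$ is free on the $g^X_j$, since the coordinates of a graph are values of closed graphs divided by $c$. The bases for the words $X\ot V_i^*$ decompose $X$ over $S$ into a direct sum of the $V_i$. So we have an $S$-point of the variety of ribbon structures with the fusion rules of $\cB$. Over $K'$ it lies in the orbit of $\cB$ under changes of bases. By Ocneanu rigidity \cite[\S2.7]{ENO} all orbits are open, and hence closed. Thus the base change along $S\to K$ is equivalent to $\cB_K$, after adjoining direct sums. The $\cO$-spans of the graphs satisfy (F1)--(F3) with $\kappa=c^2$.
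\end{proof}

\subsection{Closed forms}
A form is {\em closed} if each $\cT(X,Y)$ is the unit ball of a norm, and
\begin{equation}\label{mult}
\|g\ot g'\|=\|g\|\,\|g'\|\qquad\text{for } g\in H(X),\ g'\in H(X').
\end{equation}
We will often use that the braiding sends $g\ot g'$ to $g'\ot g$.

\begin{lemma}\label{closure}
(a) Every $\kappa$-form is contained in a closed $\kappa$-form with the same objects.

(b) A ribbon functor between closed forms, possibly over an extension of large fields, which preserves integral morphisms also preserves norms.
\end{lemma}

\begin{proof}
(a) For $g\in H(X)$ put
$$\|g\|_0=\inf\{|a|: g\in a\cT(\one,X)\},\qquad\|g\|_*=\sup\{|fg|: f\in\cT(X,\one)\}.$$
By (F2) and (F3), $\|g\|_*\le\|g\|_0\le|\kappa|^{-1}\|g\|_*$. For tensor products, $\|\cdot\|_0$ is submultiplicative and $\|\cdot\|_*$ is supermultiplicative. Hence the limit
$$\|g\|=\lim\|g^{\ot n}\|_0^{1/n}=\lim\|g^{\ot n}\|_*^{1/n}$$
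exists, lies between $\|g\|_*$ and $\|g\|_0$, and satisfies \eqref{mult}. Moreover $\|g^{\ot n}\|_0\le|\kappa|^{-1}\|g\|^n$. Expanding and reordering the factors, we get
$$\|(g+g')^{\ot n}\|_0\le|\kappa|^{-2}\max(\|g\|,\|g'\|)^n .$$
So $\|\cdot\|$ is a norm. Integral morphisms do not increase it.

Transport this norm to $\Hom(X,Y)=H(Y\ot X^*)$. Under this identification, composition and tensor product are given by a tensor product of vectors followed by structure maps. Hence the unit balls satisfy (F1). Conditions (F2) and (F3) are clear.

(b) Such a functor does not increase $\|\cdot\|_0$ and does not decrease $\|\cdot\|_*$.
\end{proof}

\begin{lemma}\label{trivial}
In a closed form, an object isomorphic to $\one^{\oplus m}$ is isometric to $\one^{\oplus m}$.
\end{lemma}

\begin{proof}
Put $\bar H(X)=\cT(\one,X)\ot_\cO k$. We first show that
\begin{equation}\label{cross}
\bar H(X)\ot_k\bar H(X')\longrightarrow\bar H(X\ot X')
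\end{equation}
is always injective. Otherwise choose a non-zero element $\sum_{j=1}^rg_j\ot g'_j$ of the kernel, with $r$ minimal over all $X$ and $X'$. Then the $g_j$ are linearly independent, and so are the $g_j'$. By \eqref{mult}, $r\ge2$. Multiply the relation by $g_1$, and subtract its image under the braiding of the first two factors:
$$\sum_{j\ge2}(g_1\ot g_j-g_j\ot g_1)\ot g'_j=0 .$$
By minimality, $g_1\ot g_2=g_2\ot g_1$ in $\bar H(X\ot X)$. So $g_1$ and $g_2$ generate a commutative subalgebra of $\bigoplus_n\bar H(X^{\ot n})$. It is a polynomial ring, by \eqref{mult} and because a binary form over $k$ is a product of linear forms.

Lift $g_1,g_2$ to $\cT(\one,X)$ and put $u=g_1\ot g_2-g_2\ot g_1$, so that $\|u\|<1$. After reordering the factors, $u^{\ot n}$ lies in $\cT(\one,X^{\ot n})\ot_\cO\cT(\one,X^{\ot n})$. Its reduction in this tensor product is the non-zero polynomial $(x_1y_2-x_2y_1)^n$. So some product of two integral linear forms takes a unit value on it. By (F3), $\|u\|^n\ge|\kappa|^2$ for all $n$, a contradiction.

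Now let $Y$ be isomorphic to $\one^{\oplus m}$. Then $\id_Y\in H(Y)\ot_K H(Y^*)$. Since \eqref{cross} is injective, $\id_Y=\sum g_jf_j$, where the $g_j$ form a basis of $\cT(\one,Y)$ and the $f_j$ are integral.
\end{proof}

\subsection{Adding objects}

\begin{prop}\label{enlarge}
The category $\cB$ has a closed $\kappa$-form with the following properties.
\begin{enumerate}
\item[(K)] Let $\phi\colon X\to Y$ be a morphism, and let $\psi_n\colon Z_n\to X$ be countably many integral morphisms with $\phi\psi_n=0$. Then all the $\psi_n$ factor integrally through one integral monomorphism $N\to X$ with image $\ker\phi$.
\item[(U)] Let $\cdots\to X_2\to X_1\to\one$ be integral morphisms such that $d(X_n)$ is bounded and each composite $X_n\to\one$ has norm 1. Then there is an object $X_\infty$ with $d(X_\infty)\le\sup d(X_n)$, and compatible integral morphisms $X_\infty\to X_n$, such that $X_\infty\to\one$ has norm 1.
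\end{enumerate}
\end{prop}

\begin{proof}
We describe two ways to enlarge a closed $\kappa$-form $\cT$ without changing $\kappa$.

{\em Complexes.} Take as objects the bounded complexes $C$ in $\cT$ with integral differentials and with cohomology only in degree 0. Morphisms are homotopy classes of chain maps, and a class is integral if it has an integral representative. By semisimplicity this is a ribbon category equivalent to $\cT$. Conditions (F1) and (F2) are clear.

To check (F3), choose an orthonormal basis of $H(C^0)$ adapted to the subspaces of coboundaries and cocycles. Let $g_j$ be the basis vectors which are cocycles but not coboundaries, and $f_j$ the corresponding members of the dual basis. Then $g_j$ and $\kappa f_j$ are integral chain maps, and $\sum g_jf_j=e_C$. Now apply Lemma \ref{closure}.

This provides the object required in (K). Indeed, we may assume that $\phi$ is an integral epimorphism, and take for $N$ the complex $X\to Y$.

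{\em Ultrapowers.} Fix a non-principal ultrafilter on $\mathbb N$. The bounded sequences in $K$, modulo those which tend to 0 along the ultrafilter, form a large field $K^\sharp$. Take as objects the sequences $(X_n)$ with $d(X_n)$ bounded. Morphisms are bounded sequences modulo null sequences, with the limit norm. Conditions (F1)--(F3) and \eqref{mult} pass to the limit, since $\dim H(X)$ terms suffice in (F3).

The constant sequences span a full subcategory equivalent to $\cB_{K^\sharp}$. We check that every sequence is isomorphic to a constant one. Fix objects $L_i\in\cT$ which represent the $V_i$. Orthonormal bases of the spaces $\Hom(L_i,X_n)$ give an integral isomorphism $\bigoplus L_i^{\oplus m_i}\to X_n$. By (F3) for $X_n\ot L_i^*$, its inverse has norm at most $|\kappa|^{-1}$. The multiplicities $m_i$ are constant along the ultrafilter, as required.

This provides the object required in (U), namely $X_\infty=(X_n)$.

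Start from Proposition \ref{exist} and Lemma \ref{closure}, and build closed $\kappa$-forms $\cT_\alpha$ over large fields $K_\alpha$ for all countable ordinals $\alpha$. At a successor, apply both constructions. At a limit, take the union, extend scalars to a large field, and apply Lemma \ref{closure}(a). By Lemma \ref{closure}(b) all the transition functors preserve norms.

Take the union over $\alpha<\omega_1$. Any countable set of data in the union appears at some stage. Hence the field is large, and the form is closed and satisfies (K) and (U).
\end{proof}

We fix such a form $\cT$, and objects $L_i$ as above.

\section{Basic results: volume and exactness}\label{volume}

\subsection{The volume}
The isometry classes of non-zero objects form a commutative monoid under $\ot$. Such a monoid has an invariant mean on bounded functions. We choose one that is also invariant under $Z\mapsto Z^*$. For a real function $F$ with $F(Z)/d(Z)$ bounded, let $\E F$ be the mean of $F(Z)/d(Z)$ multiplied by $\sum_id(L_i)^2$. Then
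\begin{equation}\label{mean}
\E\, F(Z\ot Y)=d(Y)\,\E\, F(Z),\qquad \E\dim\Hom(Z,X)=d(X).
\end{equation}
The second formula follows from the first and from $\sum_id(L_i)\dim\Hom(Z,L_i)=d(Z)$.

For an isomorphism $\phi\colon X\to Y$ we define
$$\nu(\phi)=\E\; v\big(\det\Hom(Z,\phi)\big),$$
where the determinant is taken in orthonormal bases. Clearly $\nu$ is additive under composition, and by \eqref{mean}
$$\nu(a\id_X)=d(X)v(a),\qquad\nu(\phi\ot\id_{Y'})=d(Y')\nu(\phi).$$

\begin{lemma}\label{nu}
Let $\phi\colon X\to Y$ be an isomorphism of non-zero objects.

(a) One has $\nu(\phi^*)=\nu(\phi)$.

(b) If $\phi$ is integral, then $d(Y)\,\nu(\phi)\ge\log\|\phi^{-1}\|$. In particular $\nu(\phi)\ge0$, with equality only for isometries.
\end{lemma}

\begin{proof}
(a) The trace pairs $\Hom(Z,X)$ with $\Hom(Z^*,X^*)$. By (F2) and (F3), the valuation of its determinant in orthonormal bases lies between 0 and $v(\kappa)\dim\Hom(Z,X)$. The maps $\Hom(Z,\phi)$ and $\Hom(Z^*,\phi^*)$ are transposes of each other. Hence $|\nu(\phi)-\nu(\phi^*)|\le v(\kappa)d(X)$. Apply this to $\phi^{\ot n}$, for which $\nu(\phi^{\ot n})=n\,d(X)^{n-1}\nu(\phi)$, and let $n\to\infty$.

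(b) Let $u\in H(X\ot Y^*)$ correspond to $\phi^{-1}$. Then $(\phi\ot\id)u$ is the coevaluation, which is integral. The map $\Hom(Z,\phi\ot\id_{Y^*})$ does not increase norms. By \eqref{mult}, on the subspace $u\ot\Hom(Z,\one)$ it divides them by at least $\|\phi^{-1}\|$. So its determinant has valuation at least $\dim\Hom(Z,\one)\cdot\log\|\phi^{-1}\|$. Now apply $\E$.
\end{proof}

\subsection{Kernels and covers}
By a {\em kernel} of $\phi\colon X\to Y$ we now mean an integral monomorphism $N\to X$ with image $\ker\phi$, through which every integral morphism killed by $\phi$ factors integrally. {\em Cokernels} are defined dually. Both are preserved by tensor products, by adjunction.

\begin{lemma}\label{kernels}
Every morphism has a kernel and a cokernel.
\end{lemma}

\begin{proof}
Suppose $\phi$ has no kernel. Using (K), we construct integral monomorphisms $N_\alpha\to X$ with image $\ker\phi$, for all $\alpha<\omega_1$, such that for $\alpha<\beta$ the isomorphism $N_\alpha\to N_\beta$ is integral and is not an isometry. By Lemma \ref{nu}, the real numbers $\nu(N_0\to N_\alpha)$ increase strictly. This is impossible for a sequence indexed by $\omega_1$. Cokernels exist by duality.
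\end{proof}

An integral morphism therefore factors as a cokernel followed by an integral monomorphism. We call the middle object its {\em integral image}. Pullbacks of integral morphisms are defined as kernels, and they are preserved by the functors $\cT(Z,-)$.

For an integral epimorphism $\phi$, put
$$\nu(\phi)=\E\,\len\operatorname{coker}\cT(Z,\phi)\ge0 .$$
For isomorphisms this agrees with the previous definition. We call $\phi$ a {\em cover} if $\nu(\phi)=0$.

\begin{prop}\label{exact}
(a) The covers are exactly the cokernels.

(b) Covers are stable under composition, direct sums, tensor products, and pullback along integral morphisms. If $\phi,\psi$ are integral and $\psi\phi$ is a cover, then so is $\psi$.

(c) A morphism $X\to\one$ is a cover if and only if it has norm 1.
\end{prop}

\begin{proof}
(a) Let $\pi\colon X\to C$ be a cokernel, with kernel $i\colon N\to X$. Choose a retraction $r$ of $i$, and put $\chi=(r,\pi)\colon X\to N\oplus C$. The sequence
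$$0\to\cT(Z,N)\to\cT(Z,X)\to\cT(Z,C)$$
is exact, so $\nu(\chi)=\nu(\pi)$. The same argument for the dual sequence gives $\nu((\chi^{-1})^*)=\nu(i^*)$. By Lemma \ref{nu}(a), $\nu(\pi)+\nu(i^*)=0$. Both terms are non-negative, so $\pi$ is a cover.

If $\phi\colon X\to Y$ is an integral epimorphism with integral image $I$, it follows that $\nu(\phi)=\nu(I\to Y)$. The converse now follows from Lemma \ref{nu}(b).

(b) The statement on tensor products follows from (a). The others follow by comparing lengths of cokernels. For instance, the cokernel of a pullback of a map of modules embeds in the cokernel of that map.

(c) By Lemma \ref{trivial}, the integral image of a non-zero $f\in\cT(X,\one)$ is isometric to $\one$. So $f=af'$, where $a\in\cO$ and $f'$ is a cover. A cover of $\one$ is not divisible by any element of $\fm$. Hence $\|f\|=|a|$, and $f$ is a cover exactly when $|a|=1$.
\end{proof}

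\section{Projective objects}\label{projectives}

\subsection{Essential covers}
A {\em refinement} of a cover $f\colon X\to Y$ is an integral $\phi\colon X'\to X$ such that $f\phi$ is a cover. We call $f$ {\em essential} if every refinement is a cover.

A direct sum of essential covers is essential. It suffices to check this for $f\oplus\id\colon X\oplus W\to Y\oplus W$. Let $E\to X\oplus W$ be a refinement. Then $E\to W$ is a cover. Its kernel covers $Y$ by pullback, and hence covers $X$. Adding the lengths of the cokernels, we see that $E\to X\oplus W$ is a cover.

\begin{lemma}\label{essential}
Every cover $f\colon X\to\one$ has a refinement $\phi$ such that $f\phi$ is essential.
\end{lemma}

\begin{proof}
The function $d$ takes finitely many values in each bounded interval. So we can choose a refinement $X_0$ with $d(X_0)$ minimal. Every refinement of $X_0\to\one$ is an epimorphism, since its integral image is again a refinement.

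If $X_0\to\one$ is not essential, the integral image of a suitable refinement is a refinement $X_1\to X_0$ which is an isomorphism but not an isometry. Continue in this way, using (U) on a cofinal sequence at each countable limit ordinal. By minimality, all the maps $X_\alpha\to X_0$ are isomorphisms. The numbers $\nu(X_\alpha\to X_0)$ increase strictly, so the process stops before $\omega_1$.
\end{proof}

The next proposition is the main finiteness result. It is the analog of the fact that a cyclic module over a group ring has rank at most the order of the group.

\begin{prop}\label{bound}
If $f\colon X\to\one$ is essential, then $\dim\Hom(X,L)\le d(L)$ for every object $L$. In particular, $d(X)\le\sum_id(L_i)^2$.
\end{prop}

\begin{proof}
Fix $0\ne a\in\fm$. Put $U_1=\cT(X,L)$ and $U_0=aU_1$. For a lattice $U$ between $U_0$ and $U_1$, let $I_Z(U)$ be the image of the composition map
$$U\ot_\cO\cT(Z,X)\longrightarrow\cT(Z,L)/a\cT(Z,L),$$
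and put $\lambda(U)=\E\len I_Z(U)$. Then $0\le\lambda(U)\le d(L)v(a)$.

We claim that if $U\ne U_0$, there is a lattice $U'$ with $U_0\subset U'\subsetneq U$ and
\begin{equation}\label{drop}
\lambda(U)-\lambda(U')\ge\len(U/U').
\end{equation}
Let $E\to U\ot_\cO X$ be the pullback of $a\id_L$ along the evaluation $U\ot_\cO X\to L$. It is an integral isomorphism, and $I_Z(U)=\big(U\ot_\cO\cT(Z,X)\big)/\cT(Z,E)$. By Lemma \ref{trivial}, the integral image of $E$ in $U\ot_\cO\one$ is $U'\ot_\cO\one$ for a lattice $U'\subset U$. We have $U_0\subset U'$ because $U_0\ot_\cO X$ maps integrally to $E$.

The morphism $f$ induces a map $I_Z(U)\to(U/U')\ot_\cO\cT(Z,\one)$ which kills $I_Z(U')$. Since $f$ is a cover, the length of its cokernel has mean zero. This gives \eqref{drop}.

If $U'=U$, then $E$ refines the essential cover $U\ot_\cO X\to U\ot_\cO\one$. So $E\to U\ot_\cO X$ is an isometry. The evaluation is then divisible by $a$, which means that $U=U_0$. This proves the claim.

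Consider now the lattices $U$ with $\lambda(U_1)-\lambda(U)\ge\len(U_1/U)$. They include $U_1$. Along a decreasing chain of such lattices the lengths $\len(U_1/U)$ converge, so the corresponding norms converge uniformly. The intersection of the chain is the unit ball of the limit norm, and it satisfies the same inequality. By Zorn's lemma there is a minimal such $U$, and by the claim it is $U_0$. Hence
$$v(a)\dim\Hom(X,L)=\len(U_1/U_0)\le\lambda(U_1)\le d(L)v(a).\qedhere$$
\end{proof}

\subsection{A projective generator}
An object $Q$ is {\em projective} if $\cT(Q,-)$ sends covers to surjections. By Proposition \ref{exact}(b), this holds if and only if every cover of $Q$ has an integral section.

Integral idempotents split integrally, by Lemma \ref{kernels}, and the rings $\cT(X,X)$ are finite over the henselian ring $\cO$. So the Krull--Schmidt theorem holds for decompositions up to isometry.

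\begin{prop}\label{proj}
Every object is covered by a projective object. Up to isometry, there are finitely many indecomposable projective objects.
\end{prop}

\begin{proof}
We first find an essential cover $P\to\one$ such that every refinement by an essential cover is an isometry. If there were none, we could build a tower of essential covers $X_\alpha\to\one$, $\alpha<\omega_1$, in which no $X_{\alpha+1}\to X_\alpha$ is an isometry. At limit ordinals we use (U), which applies by Proposition \ref{bound}, followed by Lemma \ref{essential}. All the maps in the tower are covers. So $d(X_\alpha)$ is non-decreasing and bounded, hence eventually constant. From then on the maps are isomorphisms and their volumes increase strictly, which is impossible.

Let $Y\to P$ be a cover. Choose $Y'\to Y$ such that $Y'\to\one$ is an essential cover. Then $Y'\to P$ is an isometry, so $Y\to P$ has an integral section. Thus $P$ is projective. For every $X$, the object $P\ot X$ is projective by adjunction, and it covers $X$.

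Now let $Q$ be the sum of $r$ pairwise non-isometric indecomposable projectives. Put $L=\bigoplus L_i$, $\Lambda=\cT(Q,Q)$ and $U=\cT(Q,L)$. Each summand of $Q$ has a non-zero morphism to $L$. Hence the $\Lambda$-module $U/\fm U$ has at least $r$ composition factors.

Lift a composition series to a flag of direct summands $F_0=0\subset F_1\subset\cdots$ of the $\cO$-module $U$. There is a non-zero $a\in\fm$ such that all the lattices $U_j=F_j+aU$ are $\Lambda$-stable. Let $I_j$ be the integral image of
$$(\mathrm{ev},a)\colon (U_j\ot_\cO Q)\oplus L\longrightarrow L .$$
Since $Q$ is projective, $\cT(Q,I_j)=U_j$. So the inverse of $I_{j-1}\to I_j$ has norm at least $|a|^{-1}$. By Lemma \ref{nu}(b), each of these maps has volume at least $v(a)/d(L)$. The sum of the volumes is at most $\nu(a\id_L)=d(L)v(a)$. Therefore $r\le d(L)^2$.
\end{proof}

\section{Proof of the integrality in the ribbon case}

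\begin{prop}\label{ribbon}
The ribbon fusion category $\cB$ has a compatible model $\cM$ over the valuation ring of a large field. The category of lattices of $\cM$ is equivalent to $\cT$ with its integral morphisms.
\end{prop}

\begin{proof}
Let $G$ be the sum of the indecomposable projectives. Put $A=\cT(G,G)^{\rm op}$ and $\omega=\cT(G,-)$. The functor $\omega$ takes values in $A$-lattices. It preserves kernels and sends covers to surjections.

An $A$-linear map $\omega X\to\omega Y$ comes from a unique morphism $X\to Y$, because $G$ contains every simple object. This morphism is integral, since its composite with a cover $G^{\oplus m}\to X$ is. Every $A$-lattice is a quotient of some $A^m$ by a saturated submodule. That submodule is $\omega N$ for a kernel $N\to G^{\oplus m}$, and the lattice is $\omega$ of its cokernel. So $\omega$ is an equivalence.

We obtain a ribbon structure on $A$-lattices whose tensor product is exact in each variable. It is therefore given by \eqref{eqT}, and this formula extends it to a right exact braided structure on the category $\cM$ of finitely presented modules. Condition (M1) is clear. Condition (M2) holds because $Q^*$ is a retract of $Q^*\ot Q\ot Q^*$.

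For (M3) we show that every $N\in\cM_k$ is a direct summand of the reduction of a lattice. Write $N$ as a quotient of $A_k^m$. In a suitable basis of $A^m$, the algebra $A$ acts by block matrices $\left(\begin{smallmatrix}\alpha&\beta\\ \gamma&\delta\end{smallmatrix}\right)$, where the blocks $\delta$ reduce to the action on $N$, and all the blocks $\gamma$ are divisible by some non-zero $a\in\fm$. Rescale the basis so that the off-diagonal blocks become $\sqrt a\,\beta$ and $\gamma/\sqrt a$. This gives a lattice $Y$ whose reduction is block diagonal.

Since $A\ot Y$ and $Y\ot A$ are projective, so are $A_k\ot N$ and $N\ot A_k$. Now Lemma \ref{criterion} applies.
\end{proof}

\section{Proof of the integrality in the general case}\label{general}

\subsection{Local models}
An algebra $R$ in a finite tensor category is called {\em exact} if $Q\ot N$ is a projective $R$-module for every projective object $Q$ and every right $R$-module $N$. Coulembier, Stroi\'nski and Tubbenhauer \cite{CST} proved that, over an algebraically closed field, an algebra without non-zero nilpotent ideals is exact.

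\begin{prop}\label{local}
Every fusion category $\cC$ has a model over $\cO_0$, compatible with a given braiding, spherical or ribbon structure.
\end{prop}

\begin{proof}
We choose a ribbon fusion category $\cB$ and a dominant central functor $F\colon\cB\to\cC$ which preserves the given structure. If $\cC$ is ribbon, take $\cB=\cC$. If it is spherical, take its center. If it is braided, take its sphericalization \cite[\S7.21]{EGNO}, which inherits the braiding. In general, take the sphericalization of the center.

By \cite[Lemma 3.5]{DMNO}, there is a connected separable commutative algebra $R$ in $\cB$ such that $\cC$ is the category of $R$-modules and $F=-\ot R$. The algebra $R$ has no proper non-zero ideals.

Let $\cT$, $\cM$ and $G$ be as in Proposition \ref{ribbon}. Represent $R$ by any object of $\cT$. For $f\colon X\to R$ and $g\colon Y\to R$, let $f\cdot g\colon X\ot Y\to R$ be their product. Since $\|f\cdot g\|\le C\|f\|\|g\|$ for a constant $C$, the limit
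$$\|f\|'=\lim\|f^{\cdot n}\|^{1/n}$$
exists and is finite. Because $R$ is commutative, reordering a product changes it only by a braid. As in Lemma \ref{closure}, it follows that $\|\cdot\|'$ is an ultrametric seminorm. It satisfies
$$\|f\cdot g\|'\le\|f\|'\|g\|',\qquad\|f\phi\|'\le\|f\|'\|\phi\|,\qquad\|f^{\cdot n}\|'=(\|f\|')^n,$$
and takes the value 1 on the unit of $R$. The morphisms of seminorm zero are those which factor through a certain proper ideal of $R$. So $\|\cdot\|'$ is a norm.

Its unit ball in $\Hom(G,R)$ is an $A$-lattice. From now on we represent $R$ by this lattice. Then $\|f\|=\|f\|'$ whenever the source of $f$ is projective. Composing with projective covers, we see that the multiplication and the unit are integral. So $R$ is an algebra in $\cM$.

The reduction $R_k$ has no non-zero nilpotent ideal. Indeed, a non-zero morphism from $G_k$ to such an ideal would lift to a morphism $f\colon G\to R$ with $\|f\|'=1$ and $\|f^{\cdot n}\|'<1$ for some $n$. By Lemma \ref{brauer}(a) and \cite{CST}, $R_k$ is exact.

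The $R$-modules in $\cM$ are the finitely presented modules over the order $\End_R(G\ot R)^{\rm op}$. They form a monoidal category under $\ot_R$, with generic fiber $\cC_K$ and unit $R$. The projective objects are the summands of the free modules $Q\ot R$ with $Q$ projective. Such a module has dual $Q^*\ot R$, which gives (M2). For an $R_k$-module $N$, the products of $N$ with $Q_k\ot R_k$ on either side are isomorphic to $Q_k\ot N$, which is projective. So Lemma \ref{criterion} gives (M3). The given structure is integral on free modules because $F$ preserves it.

We have found a compatible model over $\cO$. The model and its equivalence with $\cC_K$ consist of finitely many elements of $\cO$ and of $K$ which satisfy polynomial equations over $\Qb$. The theory of algebraically closed non-trivially valued fields is model complete \cite{Ro}. Hence the same system has a solution in $\cO_0$ and $\Qb$.
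\end{proof}

\subsection*{Proof of Theorem \ref{main1}}
All the structure matrices of $\cC$ and their inverses have entries in $\cO_{F_0}[1/n]$, for some number field $F_0$ and some integer $n$. This gives a model over that ring, with $A$ a product of copies of the ring.

For each prime of $F_0$ dividing $n$, extend it to $\Qb$ and apply Proposition \ref{local}. These finitely many models, and their indecomposable projectives, are defined over a finite Galois extension $F$ of $F_0$. Taking Galois conjugates, we get a model over every localization $\cO_{F,\fp}$.

By \eqref{regular}, at each of the exceptional primes the vector $\sum d(V_i)[V_i]$ is a combination of all the classes $[P_N]$ with positive real coefficients. A rational system of linear equations with a positive real solution has a positive rational one. Hence there is a single object $G\in\cC$ which is the generic fiber of a projective generator at every prime.

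The model at $\fp$ is now given by an order in $\End(G)^{\rm op}$ and by lattices in $\Hom(G,G\ot G)$, $\Hom(G,\one)$, $\Hom(G,G^*)$ and $\Hom(G,{}^*G)$. Its structure maps are the restrictions of those of $\cC$. For $\fp\nmid n$ these lattices are localizations of fixed lattices over $\cO_F[1/n]$. So their intersections over all $\fp$ are $\cO_F$-lattices with the prescribed localizations. Integrality of the structure maps and (M1)--(M3) are local conditions, and we obtain a compatible model over $\cO_F$. The last statement of the theorem is Lemma \ref{brauer}.\qed

\subsection*{Proof of Theorem \ref{main2}}
Let $\cM$ be a model over the valuation ring $\cO_0$ of $\fp$, and suppose that $\cM_k$ is not semisimple. We will show that $\dim\cC\equiv0$ modulo $\fp$.

A morphism $u\colon X\to X^{**}$ has a trace $\Tr(u)$, which is additive in exact sequences \cite[\S4.7]{EGNO}. For any isomorphisms $u_i\colon V_i\to V_i^{**}$, we have by definition
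$$\dim\cC=\sum_i\Tr(u_i)\Tr\big((u_i^{-1})^*\big).$$
Traces on a projective object $Q$ of $\cM_k$ vanish. Otherwise $\one$ would be a summand of $Q\ot Q^*$, so it would be projective and $\cM_k$ would be semisimple.

The double dual permutes the indecomposable projectives. Let $G$ be their sum, and choose an isomorphism $u\colon G\to G^{**}$ in $\cM$. The operator $\phi\mapsto u_i^{-1}\phi^{**}u$ on $\Hom_\cC(G,V_i)$ has an eigenvector $\phi$. After rescaling $u_i$ we have $u_i\phi=\phi^{**}u$. Then $u_i$ restricts to an isomorphism $L_i\to L_i^{**}$, where $L_i$ is the lattice $\phi(G)$.

For each simple $N\in\cM_k$ with $N\cong N^{**}$, choose an isomorphism $u_N\colon P_N\to P_N^{**}$. It induces $\bar u_N\colon N\to N^{**}$. Let $m_{iN}\in\cO_0$ be the trace of the operator $\Psi$ on $\Hom(P_N,L_i)$ defined by $\Psi(\phi)^{**}=u_i\phi u_N^{-1}$. Using the socle filtration of the reduction of $L_i$, and the decomposition of $P_N$ in $\cC$, we get
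$$\Tr(u_i)\equiv\sum_Nm_{iN}\Tr(\bar u_N),\qquad\Tr\big((u_N^{-1})^*\big)=\sum_im_{iN}\Tr\big((u_i^{-1})^*\big).$$
Therefore $\dim\cC\equiv\sum_N\Tr(\bar u_N)\Tr((u_N^{-1})^*)\equiv0$, since each $P_N^*$ is projective.

So if $\fp$ does not divide $\dim\cC$, then $A_k$ is semisimple and $A$ is a product of matrix algebras over $\cO_0$. Each lattice is then a direct sum of the $L_i$, and the fusion rules are unchanged by reduction. The modules $\Hom(L_h,L_i\ot L_j)$ are lattices in the multiplicity spaces of $\cC$, and the associativity maps identify the resulting lattices. As in the previous proof, they glue over all primes not dividing $\dim\cC$. The glued lattices become free over the B\'ezout domain $\Zb[1/\dim\cC]$, which gives the required bases.

Finally, a fusion category of non-zero global dimension over $k=\Zb/\fp$ has a unique lifting to characteristic zero \cite[\S9]{ENO}, and inequivalent categories have inequivalent liftings \cite{E2}. We have just shown that $\cC$ is the lifting of $\cM_k$.\qed

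\subsection*{Proof of Corollary \ref{main3}}
We work over the ring of integers $\cO_F$ of a sufficiently large number field. Call a graph {\em integral} if it is colored as in the statement. Integral graphs in $S^3$ have values in $\End_\cM(\one)=\cO_F$.

Choose an open book on $M$ with connected binding, page $\Sigma$ and monodromy $\varphi$. The complement of a thickened page is a neighborhood of a graph, so we may assume that $\Gamma\subset\Sigma\times[0,1]$. Let $W_i$ be the state space of $\Sigma$ with boundary color $V_i$. Write $\varphi$ as a product of Dehn twists and their inverses, and let $\Phi$ be the corresponding product of twist operators on $W_i$. The twist operators have finite order. By the TQFT axioms \cite{Tu}, up to a root of unity,
$$\tau(M,\Gamma)=\sum_i\dim(V_i)\,\tr(\Phi\,\Gamma\mid W_i).$$

Let $\cS\subset\End(W_i)$ be the ring spanned by the integral graphs in $\Sigma\times[0,1]$. Integral graphs in either handlebody of a Heegaard splitting of $S^3$ span $W_i$ or its dual, and the pairing between them is integral. So those in one handlebody span a lattice in $W_i$. This lattice is preserved by $\cS$, and hence $\cS$ is a finitely generated $\cO_F$-module.

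The operator $\Phi$ normalizes $\cS$. Each twist operator is a linear combination of colored curves, so it lies in $F\cS$. On a composition factor of the $F\cS$-module $W_i$, the ring $\cS$ acts through an order in the full matrix algebra, and conjugation by $\Phi$ preserves this order. So the ratios of the eigenvalues of $\Phi$ on this factor are algebraic integers. The product of these eigenvalues is a root of unity. It follows that all eigenvalues of $\Phi$ are algebraic integers.

Thus the ring $\sum_{n\ge0}\Phi^n\cS$ is a finitely generated $\cO_F$-module, and $\tr(\Phi\,\Gamma\mid W_i)$ is an algebraic integer.\qed

\appendix
\section{Proof of Theorem \ref{links}}

\subsection{Symmetric differentials}
Let $F$ be a finite extension of $\Q_p$. We consider local systems of $F$-vector spaces on smooth connected complex varieties. The following theorem is due to Gromov and Schoen, Katzarkov, and Eyssidieux \cite{GS,Ka,Ey}. See \cite{BDDM,DM} for recent accounts, and \cite{BBT} for the language of norms.

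\begin{thm}\label{harmonic}
Let $\V$ be a semisimple local system of rank $N$ on a smooth projective variety $Y$.

(a) There is an equivariant, locally Lipschitz, pluriharmonic map $u$ from the universal cover of $Y$ to the building of norms on $F^N$. Its pullback by a morphism of smooth projective varieties is again pluriharmonic.

(b) Outside a closed set of Hausdorff codimension at least two, $u$ locally takes values in an apartment, with pluriharmonic coordinates $u_1,\dots,u_N$. For each $r\ge1$, the sum $\sum_j(\partial u_j)^r$ extends to a holomorphic section $s_r(\V)$ of $\operatorname{Sym}^r\Omega^1_Y$, which does not depend on the choice of $u$.
\end{thm}

For an arbitrary $\V$, we define $s_r$ using the semisimplification. Orthogonal sums of pluriharmonic norms are pluriharmonic, and pullbacks of semisimple local systems are semisimple \cite{Si}. So $s_r$ is additive and commutes with pullback. If all the forms $\partial u_j$ vanish, then $u$ is constant, and all eigenvalues of the monodromy have absolute value 1.

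Now let $U$ be smooth and quasi-projective. We say that $\V$ is {\em finite at infinity} if, in some normal crossing compactification $\bar U$, its monodromy around each component of the boundary $D$ has finite order. The local fundamental groups at the boundary are abelian. So the condition is equivalent to finiteness of the monodromy on every meromorphic punctured disc in $U$. In particular it is independent of $\bar U$ and stable under pullback.

By Selberg's lemma, such a $\V$ has torsion-free monodromy on a finite \'etale Galois cover of $U$. It then extends to any smooth projective compactification of this cover. By functoriality, the resulting differentials descend to sections $s_r(\V)$ on $U$. These are again additive and commute with pullback.

At a general point of $D$ the cover extracts a root of a local equation of $D$, and this identifies the bundles of logarithmic forms. Hence
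\begin{equation}\label{log}
s_r(\V)\in H^0\big(\bar U,\operatorname{Sym}^r\Omega^1(\log D)\big).
\end{equation}

\subsection{A polynomial attached to a colored configuration}
Let $\cB$ be a ribbon fusion category. Embed a number field over which it is defined and split into $F$. Fix $r\ge1$ and an object $X_0$.

For non-zero objects $X_1,\dots,X_n$, the pure braid group acts on $\Hom(V_i,X_0\ot\cdots\ot X_n)$. This defines a local system $\V_i$ on the space of distinct points $(x,z_1,\dots,z_n)$ in $\C$.

For $n\ge1$ this space is $M_{0,n+2}\times\C^*\times\C$. In its compactification $\overline M_{0,n+2}\times\mathbb P^1\times\mathbb P^1$, a loop around a boundary component is the product of a full twist on some of the strands and a power of the central full twist. These act with finite order, because the ribbon twist has finite order \cite{E1}. So $\V_i$ is finite at infinity. After passing to a finite cover of $\C^*$ it is pulled back from $M_{0,n+2}$, and hence so is $s_r(\V_i)$.

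Put $w_j=1/(x-z_j)$, and define
$$a_{X_1,\dots,X_n}=\frac1{d(X_1)\cdots d(X_n)}\sum_id(V_i)\,s_r(\V_i)\Big(\frac{\partial}{\partial x}\Big).$$
For $n=0$ this is zero.

\begin{lemma}\label{poly}
The function $a_{X_1,\dots,X_n}$ is a homogeneous polynomial of degree $r$ in $w_1,\dots,w_n$, with the following properties.
\begin{enumerate}
\item[(i)] It is invariant under permutations of the pairs $(X_j,w_j)$.
\item[(ii)] $d(X_1)\,a_{X_1,\dots,X_n}$ is additive in $X_1$.
\item[(iii)] $a_{X_1,X_2,X_3,\dots}(w,w,w_3,\dots)=a_{X_1\ot X_2,X_3,\dots}(w,w_3,\dots)$.
\item[(iv)] $a_{X_1,\dots,X_n}(w_1,\dots,w_{n-1},0)=a_{X_1,\dots,X_{n-1}}(w_1,\dots,w_{n-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The differentials $s_r(\V_i)$ are invariant under affine transformations of $\C$. So $a$ is a function of the $w_j$, homogeneous of degree $r$, and holomorphic where they are distinct and non-zero.

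Cross-ratios provide local coordinates on $\overline M_{0,n+2}$ adapted to the boundary. Hence their logarithmic differentials generate $\Omega^1(\log D)$. The value of such a differential on $\partial/\partial x$ is a sum of at most two terms $\pm w_j$. By \eqref{log} and compactness, $|a|\le C\max_j|w_j|^r$ in the complex absolute value. So $a$ extends holomorphically to $\C^n$, and is a polynomial.

Properties (i) and (ii) are clear. For (iii), fix all the points except $x$ and $z_2=z_1+t^e$. Choose $e$ so that the monodromy around $t=0$ is trivial. The pullback of $\V_i$ to the $(x,t)$-plane then extends across $t=0$, away from the points $x=z_j$, and the extension is finite at infinity. Its restriction to $t=0$ is the local system on the $x$-line in which $z_1$ has the color $X_1\ot X_2$. Since $s_r$ commutes with restriction, we get (iii).

For (iv), argue in the same way with $z_n=t^{-e}$. The restriction to $t=0$ is
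$$\bigoplus_h\Hom(V_i,V_h\ot X_n)\ot_F\Hom(V_h,X_0\ot\cdots\ot X_{n-1}),$$
with trivial monodromy on the first factors. It remains to use $\sum_id(V_i)\dim\Hom(V_i,V_h\ot X_n)=d(V_h)d(X_n)$.
\end{proof}

\begin{prop}\label{vanish}
All the polynomials $a_{X_1,\dots,X_n}$ are zero.
\end{prop}

\begin{proof}
Fix $X_2,\dots,X_n$ and the values of their variables. Let $b_m(y_1,\dots,y_m)$ be the polynomial obtained by using $m$ points of color $X_1$ in place of the first point. It is symmetric of degree at most $r$, and $b_m|_{y_m=0}=b_{m-1}$ by (iv). A monomial involves at most $r$ variables. Therefore
$$b_m(w,\dots,w)=\sum_{j=0}^r\binom mjc_j(w),$$
where the $c_j$ do not depend on $m$.

On the other hand, by (iii), $b_m(w,\dots,w)$ is the value for a single point of color $X_1^{\ot m}$. By (ii), it is a convex combination of the finitely many values for simple colors. So it is bounded in $m$. A bounded polynomial in $m$ is constant, and hence $b_1=b_0$.

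Thus deleting a point does not change $a$. After all the points are deleted, we get zero.
\end{proof}

\subsection{Proof of Theorem \ref{links}}
At a general configuration, Proposition \ref{vanish} says that all the power sums of the numbers $\partial u_j/\partial x$, taken over all $i$ with the positive weights $d(V_i)$, are zero. By the Vandermonde determinant, all these numbers are zero. Any of the $n+1$ points can play the role of $x$, so all the forms $\partial u_j$ vanish.

It follows that the eigenvalues of the monodromy have absolute value 1 on a subgroup of finite index of the pure braid group. Taking powers, we get the same for every braid which preserves the colors. This holds at every finite place, so these eigenvalues are algebraic integers.

A colored framed link is the closure of such a braid $\beta$. Up to a root of unity which accounts for the framing, its invariant is
$$\sum_i\dim(V_i)\,\tr\big(\beta\mid\Hom(V_i,X_0\ot\cdots\ot X_n)\big).$$
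The numbers $\dim V_i$ are eigenvalues of the fusion matrices, so this is an algebraic integer.\qed

\end{document}
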